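\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
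\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\dVol}{dVol}
\numberwithin{equation}{section}

\begin{document}

\title[Densities of Hermitian-Yang-Mills connections]{Siu's theorem and the ascending chain condition for densities of Hermitian-Yang-Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the upper level sets of the density of a singular Hermitian-Yang-Mills connection on a K\"ahler manifold are analytic subvarieties, and that the holonomy of the tangent cone does not change along a connected set of constant density. Both statements hold more generally in flat families of torsion-free sheaves. We then study the set of all densities. In a fixed dimension it is discrete, with no restriction on the rank. When the dimension also varies it is no longer discrete, but every bounded increasing sequence in it is eventually constant. The proofs rest on a variational formula, which expresses the density through a maximum of Chern numbers over all extensions of the sheaf to the blow-up.
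\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two basic theorems describe how a singularity of a complex analytic object changes from point to point. Siu's theorem says that the upper level sets of the Lelong numbers of a closed positive current are analytic \cite{Siu}. Varchenko's theorem says that the spectrum of an isolated hypersurface singularity is constant in families with constant Milnor number \cite{Varchenko}. There is a parallel theory for singular K\"ahler-Einstein metrics, whose volume density is measured by the normalized volume. That invariant is lower semicontinuous \cite{BlumLiu} and constructible \cite{Xu}, and in a fixed dimension its values can accumulate only at zero \cite{XuZhuang}.

For a Hermitian-Yang-Mills (HYM) connection, the corresponding invariant is the density of the Yang-Mills energy. The monotonicity formula shows that it exists and is upper semicontinuous for the Euclidean topology \cite{Price, Tian}. By the work of Bando-Siu \cite{BandoSiu} and Tian \cite{Tian}, the set where it is positive is analytic, also for limits of connections, and it is an integer at a general point of a component of codimension two. For the meaning of these integers see \cite{SibleyWentworth, NaberValtorta}. At an arbitrary point, Chen and Sun proved that the tangent cone is unique and determined it from the stalk of the underlying sheaf \cite{ChenSunAlg, ChenSunInv}. Earlier cases are in \cite{JacobSaEarpWalpuski, ChenSunDuke, ChenSunGT}.

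These results treat one point at a time, or the general point of the top stratum. They leave open whether the density stratifies the singular set by subvarieties, what stays constant along such a stratum, and how the possible densities are distributed. Siu's theorem itself does not apply. The current $\Tr(F_A\wedge F_A)$ has positive trace with respect to the K\"ahler form, but it is in general not a positive current. The purpose of this paper is to answer these three questions.

\subsection{Main results}

Throughout, $X$ is a complex manifold of dimension $n\geq 3$. It is assumed to be K\"ahler whenever connections are involved. By an \emph{ideal HYM connection} we mean a pair $(A,\Sigma)$, where $A$ is an admissible HYM connection on a reflexive sheaf and $\Sigma$ is an effective analytic cycle of codimension two, possibly zero. Uhlenbeck limits of HYM connections are of this form \cite{Tian}. The \emph{density} of the pair is
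\begin{equation}\label{eqn:density}
\Theta(x)=\lim_{\rho\to0}\ \frac{(n-2)!}{8\pi^n\rho^{2n-4}}\int_{B_\rho(x)}|F_A|^2\dVol\ +\ \mult_x\Sigma\ .
\end{equation}
The tangent cone of $A$ at $x$ is a direct sum of cones over stable sheaves on $\PP^{n-1}$. We list their slopes modulo $\ZZ$, each repeated according to the rank:
$$
\mu_1(x),\dots,\mu_r(x)\in\RR/\ZZ\ ,\qquad r=\rk A\ .
$$
This unordered list will be called the \emph{spectrum} at $x$. It records the eigenvalues of the holonomy of the tangent cone around the Hopf circles. We write
$$
\beta(u)=\{u\}^2-\{u\}+\tfrac16
$$
for the periodic Bernoulli function, where $\{u\}$ is the fractional part. It is even and continuous, and it has mean zero.

\subsubsection{Analyticity}

\begin{thm}[{\sc Analyticity of level sets}]\label{thm:siu}
Let $(A,\Sigma)$ be an ideal HYM connection on a K\"ahler manifold $X$.
\begin{itemize}
\item[(I)] For every $c\in\RR$, the set $\{x\in X:\Theta(x)\geq c\}$ is a closed analytic subvariety. On a compact set, $\Theta$ takes finitely many values.
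\item[(II)] Every $x\in X$ has a neighborhood $U$ such that
$$
\Theta(x)-\Theta(y)\ \geq\ \frac12\sum_{j=1}^r\beta(\mu_j(x)-a)-\frac12\sum_{j=1}^r\beta(\mu_j(y)-a)
$$
for all $y\in U$ and all $a\in\RR$.
\item[(III)] The spectrum is constant on every connected subset of $X$ on which $\Theta$ is constant.
\end{itemize}
\end{thm}

\subsubsection{A variational formula and flat families}

Let $\cE$ be a torsion-free sheaf of rank $r$ near $x$, and let $p:\widehat X\to X$ be the blow-up of $x$, with exceptional divisor $D\simeq\PP^{n-1}$. We identify Chern characters on $D$ with rational numbers. For an extension $E$ of $\cE$ across $D$ (see Definition \ref{def:extension}) and $a\in\RR$, put
\begin{equation}\label{eqn:phi}
\phi_a(E)=-\ch_2(E|_D)+\Bigl(a+\frac12\Bigr)\deg(E|_D)-\frac r2\Bigl(a^2+a+\frac16\Bigr)\ ,
\end{equation}
and define
\begin{equation}\label{eqn:Phi}
\Phi_{\cE,x}(a)=\sup_E\ \phi_a(E)\ ,\qquad \Theta(\cE,x)=\int_0^1\Phi_{\cE,x}(a)\,da\ .
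\end{equation}
We shall see that the supremum is attained, and that $\Phi_{\cE,x}$ is continuous and periodic. Let $\cC(\cE)$ denote the codimension two cycle of $\cE^{**}/\cE$.

\begin{thm}[{\sc Variational formula}]\label{thm:variational}
Let $A$ be an admissible HYM connection on $\cE^{**}$. Then the density and the spectrum of $(A,\cC(\cE))$ satisfy
$$
\Phi_{\cE,x}(a)=\Theta(x)-\frac12\sum_{j=1}^r\beta(\mu_j(x)-a)\ .
$$
In particular, $\Theta(x)=\Theta(\cE,x)$.
\end{thm}

No stability condition enters \eqref{eqn:Phi}, and this makes the formula suitable for families.

\begin{thm}[{\sc Semicontinuity in families}]\label{thm:family}
Let $T$ be a reduced complex space. Let $\cE$ be a coherent sheaf on $X\times T$, flat over $T$, with torsion-free fibers $\cE_t$.
\begin{itemize}
\item[(I)] For every $c\in\RR$, the set $\{(x,t):\Theta(\cE_t,x)\geq c\}$ is a closed analytic subvariety of $X\times T$. Over a compact subset of $X\times T$, only finitely many functions $\Phi_{\cE_t,x}$ occur.
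\item[(II)] Every point $(x_0,t_0)$ has a neighborhood on which $\Phi_{\cE_t,x}\leq\Phi_{\cE_{t_0},x_0}$.
\item[(III)] The function $\Phi_{\cE_t,x}$ is independent of $(x,t)$ on every connected set on which $\Theta(\cE_t,x)$ is constant.
\end{itemize}
\end{thm}

This gives bounds for the density which do not require knowing the tangent cone.

\begin{cor}\label{cor:bounds}
Let $\cE$ be a torsion-free sheaf near $x$.
\begin{enumerate}
\item If $0\to\cE'\to\cE\to\cE''\to0$ is exact and $\cE''$ is torsion-free, then $\Theta(\cE,x)\leq\Theta(\cE',x)+\Theta(\cE'',x)$.
\item Let $x\in X_2\subset X_3\subset\cdots\subset X_n=X$ be germs of submanifolds, $\dim X_k=k$, such that every $\cE|_{X_k}$ is torsion-free. Then
$$
\Theta(\cE,x)\leq\length_x\bigl((\cE|_{X_2})^{**}/\cE|_{X_2}\bigr)\ .
$$
\end{enumerate}
\end{cor}

\subsubsection{The set of densities}

Let $\cD_n\subset[0,\infty)$ be the set of densities of ideal HYM connections of arbitrary rank on K\"ahler manifolds of dimension $n$, and let $\cD=\bigcup_n\cD_n$.

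\begin{thm}[{\sc Ascending chain condition}]\label{thm:acc}
The following hold.
\begin{itemize}
\item[(I)] The set $\cD$ consists of rational numbers, and every bounded increasing sequence in $\cD$ is eventually constant.
\item[(II)] The set $\cD_n\cap[0,C]$ is finite for all $n$ and $C$. Moreover, there is a number $R(n,C)$ such that the tangent connection at any point of density at most $C$ is the direct sum of a trivial flat connection and a connection of rank at most $R(n,C)$.
\item[(III)] The set $\cD$ has accumulation points: $\frac12+\frac1{2(n-1)}\in\cD_n$ for all $n\geq3$.
\end{itemize}
\end{thm}

\begin{rmk}
The rationality of a single density, with denominator bounded in terms of the rank, can be read off from the theorem of Chen and Sun (see Lemma \ref{lem:cone}). The point of Theorem \ref{thm:acc} is that the rank is not bounded, and in (I) neither is the dimension.
\end{rmk}

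\subsection{Sketch of the proofs}

The analytic input is the theorem of \cite{ChenSunInv}. It computes the tangent cone from an \emph{optimal} extension, one whose restriction to $D$ has Harder-Narasimhan (HN) slopes in an interval of length less than one. Such extensions were constructed in \cite{ChenSunAlg} by Hecke transforms, which are the elementary modifications of Langton \cite{Langton}. The difficulty in a family is that the limit of optimal extensions is usually not optimal. To correct it one needs further Hecke transforms, and these change the Chern numbers.

We avoid making this correction. The Chern number $\phi_a$ is chosen so that its difference on two nested extensions is the degree of the quotient minus $a$ times its rank. A comparison of slopes then shows that an optimal extension with slopes in $[a,a+1)$ maximizes $\phi_a$ among all extensions. Since $\phi_a$ is preserved under flat limits, its maximum can only go up under specialization. This maximum differs from the density by a term which depends on the spectrum, and that term disappears on averaging over $a$. A similar average is used by Iyer and Simpson to express the Chern character of a parabolic bundle \cite{IyerSimpson}. Performing the Hecke transforms over a base shows that the maximum is generically constant, and analyticity follows by induction on the dimension of the base.

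For Theorem \ref{thm:acc}, we compare the vertex of the cone over a semistable sheaf with a nearby point where the cone is locally free. Semicontinuity gives a Bogomolov inequality on projective space which bounds the normalized degree by the density, independently of the rank and the dimension. This yields (I). For (II) we also bound the rank, by restricting to hyperplanes and using an inequality of Langer \cite{Langer}.

\section{A variational formula for the density}

\subsection{Admissible connections and tangent cones}

We follow the terminology of \cite{BandoSiu}.

\begin{defi}
An \emph{admissible HYM connection} $A$ on a reflexive sheaf over a K\"ahler manifold $(X,\omega)$ is the Chern connection of a Hermitian metric on the locally free locus, such that $F_A\in L^2_{loc}(X)$ and $\sqrt{-1}\Lambda_\omega F_A=\lambda\Id$ for a constant $\lambda$.
\end{defi}

Stability always means slope stability. Let $h$ be the hyperplane class of $\PP^m$, $m\geq2$. For a coherent sheaf $G$ on $\PP^m$ we write $\ch(G)=\rk G+\deg(G)h+\ch_2(G)h^2+\cdots$. If $G$ is nonzero and torsion-free, with HN factors $G_i$, we set
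$$
\delta(G)=\frac{\deg(G)^2}{2\rk G}-\ch_2(G)\ ,\qquad e(G)=\frac12\sum_i\rk(G_i)\,\mu(G_i)^2\ ,
$$
and
\begin{equation}\label{eqn:nu}
\nu(G)=\sum_i\delta(G_i)=e(G)-\ch_2(G)\ .
\end{equation}
The number $e(G)$ also makes sense on $\PP^1$. Refine the HN filtration so that its factors are stable and torsion-free, and let $\Gr(G)$ be the direct sum of these factors.

Let $q:\CC^n\setminus\{0\}\to\PP^{n-1}$ be the projection. A stable reflexive sheaf $G$ on $\PP^{n-1}$ has an admissible Hermitian-Einstein metric $H$ \cite{BandoSiu}. The \emph{cone} over $G$ is the Chern connection of $|z|^{2\mu(G)}q^*H$. It is an admissible HYM connection on $\CC^n$ with $\lambda=0$, and its curvature is $q^*F_H^0$, where $F_H^0$ is the trace-free part of $F_H$. We use the main theorem of \cite{ChenSunInv} in the following form.

\begin{thm}[{\sc Chen-Sun}]\label{thm:chen-sun}
Let $A$ be an admissible HYM connection on a reflexive sheaf $\cE$ near a point $x$ of a K\"ahler manifold. Let $E$ be a reflexive sheaf on $\widehat X$ which is isomorphic to $p^*\cE$ away from $D$, and suppose that $G=E|_D$ satisfies $\mu_{\max}(G)-\mu_{\min}(G)<1$. Then every tangent connection $A_\infty$ of $A$ at $x$ is the direct sum of the cones over the stable summands of $\Gr(G)^{**}$. The rescaled measures $|F_A|^2\dVol$ converge to
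$$
|F_{A_\infty}|^2\dVol+8\pi^2\|\Sigma_\infty\|\ ,
$$
where $\Sigma_\infty$ is the cone over the cycle $\cC(\Gr(G))$, and $\|\Sigma_\infty\|$ is its volume measure counted with multiplicities.
\end{thm}

\begin{lem}\label{lem:cone}
In the situation of Theorem \ref{thm:chen-sun}, the density of $A$ at $x$ equals $\nu(G)$.
\end{lem}

\begin{proof}
The limiting measure is conical. So the density is its mass on the unit ball $B_1$, multiplied by $(n-2)!/8\pi^n$. Let $\omega_0$ be the Euclidean K\"ahler form, and represent $h$ by the Fubini-Study form. For an integrable $(2,2)$-form $\alpha$ on $\PP^{n-1}$, integration along the fibers of $q$ gives
$$
\int_{B_1}q^*\alpha\wedge\omega_0^{n-2}=\pi^{n-2}\int_{\PP^{n-1}}\alpha\wedge h^{n-3}\ .
$$
Since $\Lambda_{\omega_0}F_{A_\infty}=0$, we have
$$
|F_{A_\infty}|^2\dVol=\Tr(F_{A_\infty}\wedge F_{A_\infty})\wedge\frac{\omega_0^{n-2}}{(n-2)!}\ .
$$
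Hence, for a stable factor $S$ of $G$, the cone over $S^{**}$ contributes
$$
\frac1{8\pi^2}\int_{\PP^{n-1}}\Tr(F_H^0\wedge F_H^0)\wedge h^{n-3}=\delta(S^{**})
$$
to the density. Here we used the Chern-Weil formula for admissible metrics \cite{BandoSiu, SibleyWentworth}. The cone over $\cC(S)$ contributes $\deg\cC(S)=\ch_2(S^{**})-\ch_2(S)$. The two contributions add up to $\delta(S)$. Finally, $\delta$ is additive in extensions of sheaves of equal slope, so $\sum_S\delta(S)=\nu(G)$.
\end{proof}

\subsection{Extensions and Hecke transforms}

In the rest of this section, $\cE$ is a torsion-free sheaf of rank $r$ near $x$, and sheaves on $\widehat X$ are germs along $D$. For a sheaf $\cF$ we write $\cF(*D)=\varinjlim_k\cF(kD)$. Recall that $\cO(-D)|_D=\cO(1)$.

\begin{defi}\label{def:extension}
An \emph{extension} of $\cE$ is a coherent subsheaf $E\subset(p^*\cE)(*D)$ such that $E(*D)=(p^*\cE)(*D)$. For $a\in\RR$, it is called \emph{$a$-optimal} if $E|_D$ is torsion-free and all its HN slopes lie in $[a,a+1)$.
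\end{defi}

For a general extension, $E|_D=E/E(-D)$ has rank $r$ but may have torsion. Since $D$ is compact, any two extensions satisfy $E(-kD)\subset E'\subset E(kD)$ for some $k$. In particular, their intersection is an extension.

The next lemma will also be applied in families.

\begin{lem}\label{lem:start}
Let $Z$ be a smooth divisor in a complex manifold, and let $\cF$ be a coherent sheaf which is torsion-free away from $Z$. Then there is a coherent subsheaf $E\subset\cF(*Z)$ such that $E(*Z)=\cF(*Z)$ and $E|_Z$ is torsion-free.
\end{lem}

\begin{proof}
Put $\cR=\cF^{**}$. Locally $\cR$ is a subsheaf of a free sheaf with torsion-free quotient. This inclusion stays injective on $Z$, so $\cR|_Z$ is torsion-free (cf.\ \cite[Sec.\ 4.1.1]{ChenWentworth}). The kernel of $\cF\to\cR$ is supported on $Z$. Let $E\subset\cR$ be the inverse image of the subsheaf of sections of the cokernel which are supported on $Z$. Then $E$ is coherent and $E(*Z)=\cF(*Z)$. A local equation of $Z$ is a nonzerodivisor on $\cR/E$, and therefore $E|_Z\to\cR|_Z$ is injective.
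\end{proof}

Suppose that $G=E|_D$ is torsion-free. Given $a$, the HN filtration provides an exact sequence $0\to S\to G\to Q\to0$, in which the slopes of $S$ are at least $a$, and $Q$ is torsion-free with slopes less than $a$. The \emph{Hecke transform of $E$ at level $a$} is the extension $E'=\ker(E\to Q)$. The inclusions $E'(-D)\subset E(-D)\subset E'$ give
\begin{equation}\label{eqn:hecke}
0\longrightarrow Q(1)\longrightarrow E'|_D\longrightarrow S\longrightarrow0\ .
\end{equation}
For reflexive sheaves the following is proved in \cite{ChenSunAlg}. We give the argument because it will be repeated over a base.

\begin{lem}\label{lem:existence}
For every $a\in\RR$ there is an $a$-optimal extension. If $\cE$ is reflexive, then every $a$-optimal extension is reflexive.
\end{lem}

\begin{proof}
Start with the extension $E$ of Lemma \ref{lem:start}. After replacing it by $E(kD)$ for large $k$, we have $\mu_{\max}(E|_D)<a+1$. Let $E'$ be the Hecke transform at level $a$. By \eqref{eqn:hecke}, $E'|_D$ is torsion-free, and
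\begin{equation}\label{eqn:improve}
\mu_{\max}(E'|_D)<a+1\ ,\qquad \mu_{\min}(E'|_D)\geq\min\{a,\ \mu_{\min}(E|_D)+1\}\ .
\end{equation}
So finitely many transforms produce an $a$-optimal extension.

Now let $\cE$ be reflexive and $E$ be $a$-optimal. Then $E$ is torsion-free, and $E^{**}/E$ is supported on a proper subvariety of $D$. By the snake lemma, the kernel of $(E^{**}/E)(-D)\to E^{**}/E$ embeds in the torsion-free sheaf $E|_D$, so it is zero. As a local equation of $D$ acts nilpotently on $E^{**}/E$, we conclude that $E=E^{**}$.
\end{proof}

\subsection{Optimal extensions as maximizers}

A coherent sheaf $\cT$ on $\widehat X$ with support in $D$ has a finite filtration whose factors are $\cO_D$-modules. The sum of these factors is a well-defined class $[\cT]\in K(D)$. We denote its rank and degree by $\rk\cT$ and $\deg\cT$, and we put
$$
\deg_a\cT=\deg\cT-a\rk\cT\ .
$$

\begin{lem}\label{lem:difference}
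If $E'\subset E$ are extensions, then $\phi_a(E)-\phi_a(E')=\deg_a(E/E')$.
\end{lem}

\begin{proof}
Put $\cT=E/E'$. Filtering $E/E'(-D)$ by $E'$, and then instead by $E(-D)$, we get
$$
[\cT]+[E'|_D]=[E|_D]+[\cT]\cdot[\cO(1)]\ .
$$
Taking Chern characters gives
$$
\deg(E'|_D)-\deg(E|_D)=\rk\cT\ ,\qquad \ch_2(E'|_D)-\ch_2(E|_D)=\deg\cT+\tfrac12\rk\cT\ .
$$
Now substitute in \eqref{eqn:phi}.
\end{proof}

\begin{prop}\label{prop:max}
Let $E_a$ be an $a$-optimal extension. Then $\phi_a(E)\leq\phi_a(E_a)$ for every extension $E$. Suppose that equality holds and that $a$ is not an HN slope of $E_a|_D$. Then $E\subset E_a$, and the support of $E_a/E$ has codimension at least two in $D$.
\end{prop}

\begin{proof}
Put $G=E_a|_D$ and $E'=E\cap E_a$. Choose $k$ with $E_a(-kD)\subset E\subset E_a(kD)$.

The sheaf $E/E'$ embeds in $E_a(kD)/E_a$. It therefore has a filtration whose factors are subsheaves of $G(-j)$, $1\leq j\leq k$. These $G(-j)$ are torsion-free with all slopes less than $a$. Hence $\deg_a(E/E')\leq0$, with equality only if $E=E'$.

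The sheaf $E_a/E'$ is a quotient of $E_a/E_a(-kD)$. It therefore has a filtration whose factors are quotients of $G(j)$, $0\leq j<k$. All slopes of these $G(j)$ are at least $a$, and a torsion sheaf on $D$ has nonnegative degree. Hence $\deg_a(E_a/E')\geq0$. If $\mu_{\min}(G)>a$, equality forces every factor to have rank zero and degree zero.

By Lemma \ref{lem:difference}, $\phi_a(E)\leq\phi_a(E')\leq\phi_a(E_a)$, and both statements follow.
\end{proof}

\begin{prop}\label{prop:formula}
Let $E$ be a $b$-optimal extension for some $b$, and let $G_i$ be the HN factors of $G=E|_D$. Then for all $a\in\RR$,
\begin{equation}\label{eqn:formula}
\Phi_{\cE,x}(a)=\nu(G)-\frac12\sum_i\rk(G_i)\,\beta(\mu(G_i)-a)\ .
\end{equation}
In particular, $\Theta(\cE,x)=\nu(G)$. The function $\Phi_{\cE,x}$ determines the slopes $\mu(G_i)$ modulo $\ZZ$, together with the ranks of the $G_i$.
\end{prop}

\begin{proof}
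Let $E'$ be any extension whose restriction $G'$ is torsion-free, with HN factors $G_i'$. Put $u_i=\mu(G'_i)-a$. By \eqref{eqn:phi} and \eqref{eqn:nu},
\begin{equation}\label{eqn:expand}
\phi_a(E')=\nu(G')-\frac12\sum_i\rk(G_i')\Bigl(u_i^2-u_i+\frac16\Bigr)\ .
\end{equation}
The number $\delta$ is unchanged by tensoring with a line bundle. So the right hand side of \eqref{eqn:formula} is unchanged when $E$ is replaced by $E(kD)$, and we may assume $b\leq a<b+1$.

Now take for $E'$ the Hecke transform of $E$ at level $a$. In \eqref{eqn:hecke}, the slopes of $Q(1)$ lie in $[b+1,a+1)$ and those of $S$ lie in $[a,b+1)$. So $E'$ is $a$-optimal, and the HN factors of $E'|_D$ are those of $Q(1)$ followed by those of $S$. Each of them is $G_i$ or $G_i(1)$, and $0\leq u_i<1$. Thus \eqref{eqn:formula} follows from \eqref{eqn:expand} and Proposition \ref{prop:max}.

Integration over $a$ gives $\Theta(\cE,x)=\nu(G)$. As a distribution on $\RR/\ZZ$, $\Phi_{\cE,x}''+r$ is the sum of the point masses of weight $\rk G_i$ at $\mu(G_i)$. This proves the last statement.
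\end{proof}

A direct sum of $a$-optimal extensions is $a$-optimal, and $\cO_{\widehat X}$ is a $0$-optimal extension of $\cO_X$. Therefore
\begin{equation}\label{eqn:additive}
\Phi_{\cE\oplus\cE',x}=\Phi_{\cE,x}+\Phi_{\cE',x}\ ,\qquad \Phi_{\cO,x}=-\tfrac12\beta\ .
\end{equation}

\subsection{Proof of Theorem \ref{thm:variational}}

\begin{lem}\label{lem:cycle}
We have $\Phi_{\cE,x}=\Phi_{\cE^{**},x}+\mult_x\cC(\cE)$.
\end{lem}

\begin{proof}
Let $\cR$ be an $a$-optimal extension of $\cE^{**}$. Let $E$ and $\cN$ be the kernel and the image of the map $\cR\to(p^*(\cE^{**}/\cE))(*D)$. Both are coherent, and $E$ is an extension of $\cE$. A local equation of $D$ is a nonzerodivisor on $\cN$, so
$$
0\longrightarrow E|_D\longrightarrow\cR|_D\longrightarrow\cN|_D\longrightarrow0
$$
is exact. The support of $\cN$ is the strict transform of the support of $\cE^{**}/\cE$, and its codimension two cycle is the strict transform of $\cC(\cE)$. Hence $\cN|_D$ is supported in codimension at least two in $D$. Its codimension two cycle is the projectivized tangent cone of $\cC(\cE)$, which has degree $\mult_x\cC(\cE)$. It follows that $E$ is $a$-optimal and that $\phi_a(E)=\phi_a(\cR)+\mult_x\cC(\cE)$.
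\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:variational}]
By Lemma \ref{lem:cycle} and \eqref{eqn:density}, we may assume that $\cE$ is reflexive. By Lemma \ref{lem:existence}, a $0$-optimal extension $E$ satisfies the hypotheses of Theorem \ref{thm:chen-sun}. So the spectrum consists of the HN slopes of $E|_D$, and $\Theta(x)=\nu(E|_D)$ by Lemma \ref{lem:cone}. The theorem is now \eqref{eqn:formula}.
\end{proof}

\section{Families of sheaves}

In this section $B$ is a ball about $0\in\CC^n$, and $p:\widehat B\to B$ is the blow-up of $0$. We fix a coherent sheaf $\cE$ on $B\times T$, flat over $T$, with torsion-free fibers. We write $\DD=D\times T$ and $\Phi_t=\Phi_{\cE_t,0}$, and we denote $p\times\mathrm{id}_T$ again by $p$.

\subsection{Relative extensions}\label{sec:relative}

In this subsection $T$ is a polydisc with center $t_0$. To \emph{shrink} $T$ means to replace it by a smaller polydisc with the same center.

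\begin{lem}\label{lem:torsion-free}
Let $Y$ be a complex manifold. A coherent sheaf $\cF$ on $Y\times T$ which is flat over $T$ with torsion-free fibers is torsion-free.
\end{lem}

\begin{proof}
We use induction on $\dim T$. Fix a point of $Y\times T$, and let $\tau$ be a coordinate on $T$ which vanishes there. Then $\tau$ is a nonzerodivisor on $\cF$, and $\cF/\tau\cF$ is torsion-free on $\{\tau=0\}$. Let $\cK\subset\cF$ be the torsion subsheaf. Since $\cF/\cK$ is torsion-free, $\cK/\tau\cK$ embeds in $\cF/\tau\cF$. No component of the support of $\cK$ lies in $\{\tau=0\}$, so $\cK/\tau\cK$ is a torsion sheaf on that hypersurface. Thus it is zero, and $\cK$ vanishes at the given point by Nakayama's lemma.
\end{proof}

\begin{lem}\label{lem:HN}
Let $\cG$ be a torsion-free sheaf on $\DD$. After shrinking $T$, there are a nowhere dense analytic subset $T'\subset T$ and a filtration
$$
0=\cG_0\subset\cG_1\subset\cdots\subset\cG_l=\cG
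$$
with torsion-free factors, such that the following holds. The factors are flat over $T\setminus T'$, and for $t\notin T'$ the fiber $\cG_t$ is torsion-free and the filtration restricts to its HN filtration.
\end{lem}

\begin{proof}
We reduce to the algebraic case. By the relative form of Theorem A \cite{GrauertRemmert}, after shrinking $T$ there is a presentation
$$
\cO(-k_1)^{\oplus N_1}\longrightarrow\cO(-k_0)^{\oplus N_0}\longrightarrow\cG\longrightarrow0\ .
$$
The first map is a matrix of homogeneous polynomials whose coefficients are holomorphic on $T$. These coefficients define a holomorphic map $\psi$ from $T$ to an affine space. The Zariski closure $V$ of $\psi(T)$ is irreducible, since $\cO(T)$ is a domain. Let $\cU$ be the cokernel of the tautological matrix on $\PP^{n-1}\times V$, so that $\cG=\psi^*\cU$.

Over the function field of $V$, take the torsion subsheaf of $\cU$ and the HN filtration of the quotient. Extend these to a filtration $\cU_0\subset\cU_1\subset\cdots\subset\cU_l=\cU$. We apply generic flatness, and the openness of torsion-freeness and of semistability \cite{MaruyamaOpen}, \cite[Sec.\ 2.3]{HuybrechtsLehn}. This gives a dense Zariski open set $V^\circ\subset V$ over which $\cU_0$ and all $\cU_i/\cU_{i-1}$ are flat, the fibers of $\cU_0$ are torsion, and the fibers of the $\cU_i/\cU_{i-1}$ are torsion-free and semistable with decreasing slopes.

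The set $T'=\psi^{-1}(V\setminus V^\circ)$ is analytic and is not all of $T$. Over $T\setminus T'$ the sheaves $\psi^*\cU_i$ are subsheaves of $\cG$, by flatness. In particular $\psi^*\cU_0$ vanishes there, because $\cG$ is torsion-free. Let $\cG_i$ be the saturation of the image of $\psi^*\cU_i$ in $\cG$. By Lemma \ref{lem:torsion-free}, saturation changes nothing over $T\setminus T'$.
\end{proof}

A \emph{relative extension} is a coherent subsheaf $E\subset(p^*\cE)(*\DD)$ such that $E(*\DD)=(p^*\cE)(*\DD)$. We write $E_t$ for its restriction to $\widehat B\times\{t\}$.

\begin{lem}\label{lem:fiber}
If $E|_\DD$ is flat over $T$ at $t$, then $E_t$ is an extension of $\cE_t$, and $E_t|_D=(E|_\DD)_t$.
\end{lem}

\begin{proof}
By flatness, the sequence $0\to E(-\DD)\to E\to E|_\DD\to0$ stays exact on the fiber over $t$. So $E_t\to E_t(*D)$ is injective. Localization commutes with restriction to the fiber, which gives $E_t(*D)=(p^*\cE_t)(*D)$.
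\end{proof}

\begin{prop}\label{prop:relative}
Let $a\in\RR$. After shrinking $T$, there are a relative extension $E$ and a nowhere dense analytic subset $T'\subset T$ with the following properties.
\begin{enumerate}
\item The sheaf $E|_\DD$ is torsion-free, and it is flat over $T\setminus T'$.
\item For $t\notin T'$, the extension $E_t$ is $a$-optimal.
\item The function $\Phi_t$ is independent of $t\in T\setminus T'$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas \ref{lem:torsion-free} and \ref{lem:start}, there is a relative extension $E$ such that $\cG=E|_\DD$ is torsion-free. Apply Lemma \ref{lem:HN}. Since $T\setminus T'$ is connected, the Hilbert polynomials of the HN factors of $\cG_t$ are independent of $t\notin T'$. We call their slopes the generic slopes of $E$. After twisting by a multiple of $\DD$, they are all less than $a+1$.

Let $\cS\subset\cG$ be the step of the filtration which collects the generic slopes that are at least $a$. Put $\cQ=\cG/\cS$ and $E'=\ker(E\to\cQ)$. This is a relative extension, and
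$$
0\longrightarrow\cQ(1)\longrightarrow E'|_\DD\longrightarrow\cS\longrightarrow0
$$
is exact. So $E'|_\DD$ is torsion-free. The sequence stays exact on the fibers over $T\setminus T'$, so the generic slopes of $E'$ satisfy \eqref{eqn:improve}. We repeat this finitely many times, shrinking $T$ and enlarging $T'$ at each step, and we arrive at (1) and (2). By Proposition \ref{prop:formula}, $\Phi_t$ is then determined by the Hilbert polynomials of the HN factors of $E_t|_D$. This gives (3).
\end{proof}

\begin{prop}\label{prop:specialization}
Suppose that $T$ is a disc. Then $\Phi_t\leq\Phi_{t_0}$ for all $t$ near $t_0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:relative}, $\Phi_t$ is equal to a fixed function $\Phi$ for all $t\neq t_0$ near $t_0$. Fix $a$, and let $E$ be the relative extension given by the same proposition. A torsion-free sheaf on $D\times T$ is flat over the disc $T$. So $E_{t_0}$ is an extension of $\cE_{t_0}$, by Lemma \ref{lem:fiber}. Moreover, the Hilbert polynomial of $E_t|_D$ is independent of $t$, and hence so is its Chern character. For small $t\neq t_0$, Proposition \ref{prop:max} now gives
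\begin{equation}\label{eqn:specialization}
\Phi(a)=\phi_a(E_t)=\phi_a(E_{t_0})\leq\Phi_{t_0}(a)\ .
\end{equation}
Since $a$ was arbitrary, $\Phi\leq\Phi_{t_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}

All the statements are local. In a coordinate chart of $X$, pull $\cE$ back by the map $(z,x,t)\mapsto(z+x,t)$. The result is flat over the space of pairs $(x,t)$, and its germ at $z=0$ over $(x,t)$ is the germ of $\cE_t$ at $x$. So it suffices to study the functions $\Phi_t=\Phi_{\cE_t,0}$ for a family on $B\times T$, where $T$ is any reduced complex space of finite dimension.

Call a set $W$ of functions on $\RR$ \emph{increasing} if $\Phi\in W$ and $\Phi\leq\Psi$ imply $\Psi\in W$. We prove the following by induction on $\dim T$.

\begin{itemize}
\item[($*$)] \emph{Locally on $T$, only finitely many functions $\Phi_t$ occur. For every increasing set $W$, the set $T_W=\{t:\Phi_t\in W\}$ is closed analytic.}
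\end{itemize}

This is clear in dimension zero. In general, choose locally a resolution of singularities $\sigma:\widetilde T\to T$, and pull the family back. The map $\sigma$ is proper and surjective, and $T_W=\sigma(\widetilde T_W)$. By Remmert's proper mapping theorem it is enough to prove ($*$) for $\widetilde T$. So we may assume that $T$ is a polydisc, and we may shrink it.

By Proposition \ref{prop:relative}, $\Phi_t$ equals a fixed function $\Phi$ outside a nowhere dense analytic subset $T'$. Through any $t\in T'$ there is a small disc which meets $T'$ only at $t$. Proposition \ref{prop:specialization}, applied to the restriction of the family to this disc, shows that $\Phi\leq\Phi_t$. Thus $T_W=T$ if $\Phi\in W$, and $T_W=T'_W$ otherwise. The induction hypothesis for $T'$ completes the proof of ($*$).

Part (I) is the case $W=\{\Phi:\int_0^1\Phi\geq c\}$, taken among continuous functions. For (II), work in a neighborhood of $t_0$ on which finitely many functions occur. If one of them, say $\Psi$, does not satisfy $\Psi\leq\Phi_{t_0}$, then $\{t:\Phi_t\geq\Psi\}$ is a closed set which misses $t_0$. Removing these finitely many sets leaves the required neighborhood. For (III), two continuous periodic functions $\Phi_t\leq\Phi_{t_0}$ with the same integral are equal. So $\Phi_t$ is locally constant on each level set of $\Theta$. \qed

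\subsection{Proof of Theorem \ref{thm:siu}}

Let $\cE$ be the reflexive sheaf which carries $A$. Locally $\Sigma=\sum_km_k\Sigma_k$ is a finite sum. Put $N=\sum_km_k$ and
$$
\cF=\cE\oplus\bigoplus_k\cI_{\Sigma_k}^{\oplus m_k}\ .
$$
Then $\cF^{**}=\cE\oplus\cO^{\oplus N}$ and $\cC(\cF)=\Sigma$. By Lemma \ref{lem:cycle}, equation \eqref{eqn:additive} and Theorem \ref{thm:variational} for $\cE$,
$$
\Phi_{\cF,x}(a)=\Theta(x)-\frac12\sum_{j=1}^r\beta(\mu_j(x)-a)-\frac N2\beta(a)\ .
$$
Now apply Theorem \ref{thm:family} to $\cF$, with $T$ a point. Parts (I) and (II) are immediate. Part (III) follows because $\Phi_{\cF,x}$ determines the spectrum, by Proposition \ref{prop:formula}. \qed

\subsection{Consequences and examples}

\begin{proof}[Proof of Corollary \ref{cor:bounds}]
For (1), pull the exact sequence back to $X\times\CC$, and consider the subsheaf $\cE'+t\cE$ of the pullback of $\cE$. It is torsion-free, and hence flat over $\CC$. Its fiber is $\cE$ for $t\neq0$ and $\cE'\oplus\cE''$ for $t=0$. Apply Theorem \ref{thm:family} (II) and \eqref{eqn:additive}.

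For (2), choose coordinates in which $X_k=\{z_{k+1}=\cdots=z_n=0\}$. Let $\cE^k$ be the pullback of $\cE|_{X_k}$ under the projection $X\to X_k$. For $k\geq3$ the map
$$
X\times\CC\longrightarrow X_k\ ,\qquad (z,t)\longmapsto(z_1,\dots,z_{k-1},tz_k)\ ,
$$
is flat near $(x,0)$. So the pullback of $\cE|_{X_k}$ under this map is torsion-free, and hence flat over $\CC$. Its fiber at $t=0$ is $\cE^{k-1}$, and its other fibers differ from $\cE^k$ by a change of coordinates. Therefore $\Theta(\cE^k,x)\leq\Theta(\cE^{k-1},x)$, and so $\Theta(\cE,x)\leq\Theta(\cE^2,x)$. The sheaf $(\cE^2)^{**}$ is locally free. By Lemma \ref{lem:cycle}, $\Theta(\cE^2,x)$ is the length in the statement.
\end{proof}

Constancy of the density also allows optimal extensions to be chosen in a family, up to codimension two.

\begin{cor}\label{cor:simultaneous}
Let $T$ be a disc with center $t_0$, and suppose that $\Theta(\cE_t,0)$ is independent of $t$. Let $E_a$ be an $a$-optimal extension of $\cE_{t_0}$ with $\mu_{\min}(E_a|_D)>a$. After shrinking $T$, there is a relative extension $E$ such that $E_t$ is $a$-optimal for $t\neq t_0$, and $E_{t_0}$ is a subsheaf of $E_a$ which agrees with it away from a set of codimension at least two in $D$.
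\end{cor}

\begin{proof}
By Theorem \ref{thm:family} (III), equality holds in \eqref{eqn:specialization}. Now use the second statement of Proposition \ref{prop:max}.
\end{proof}

Examples come from cones. The map $q$ extends to the blow-up of $\CC^n$ at the origin. If $G$ is a torsion-free sheaf on $\PP^{n-1}$, then $q^*G$ is an extension of the torsion-free sheaf $\cE_G=p_*q^*G$, and its restriction to $D$ is $G$. So for semistable $G$, Proposition \ref{prop:formula} gives
\begin{equation}\label{eqn:vertex}
\Phi_{\cE_G,0}(a)=\delta(G)-\frac{\rk G}2\,\beta(\mu(G)-a)\ .
\end{equation}
If $G$ is reflexive, the same formula holds for $\cE_G^{**}$, which agrees with $\cE_G$ away from the origin.

\begin{exam}
Let $\cE$ be the cokernel of the map $(z_1^2,\ z_2^2,\ z_3z_4):\cO\to\cO^{\oplus3}$ on $\CC^4$. It is reflexive, and it is singular along two lines. It is the cone over the cokernel $G$ of $\cO\to\cO(2)^{\oplus3}$ on $\PP^3$. This rank two sheaf is stable, since it has degree $6$ and $H^0(G(-3))=0$. So $\cE$ carries an admissible HYM connection, with density $\delta(G)=3$ and spectrum $(0,0)$ at the origin.

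At any other point of the two lines, $\cE$ is given in suitable coordinates by $(w_1^2,w_2^2,w_3)$. The corresponding sheaf $G'$ on $\PP^3$ has degree $5$ and $H^0(G'(-3))=0$, so it is again stable. The density there is $\delta(G')=7/4$, and the spectrum is $(\frac12,\frac12)$.
\end{exam}

\begin{exam}
The inequality in Theorem \ref{thm:family} (II) can be an equality at some $a$, even though the density jumps. Let $\cE$ be the cokernel of $(z_1,z_2,z_3):\cO\to\cO^{\oplus3}$ on $\CC^3$. It is the cone over $T_{\PP^2}$, so $\Phi_{\cE,0}(a)=\frac34-\beta(\frac12-a)$. There is an exact sequence $0\to\cO\to\cE\to\cI_L\to0$, where $L$ is a line through the origin. Hence $\cE$ specializes to $\cO\oplus\cI_L$, whose function is $1-\beta(a)$. At $a=0$ both functions equal $5/6$.
\end{exam}

\section{The set of densities}

\subsection{A Bogomolov inequality on projective space}

On $\PP^2$, the theorem of Drezet and Le Potier \cite{DrezetLePotier} is more precise than the next lemma. What we need is a bound that holds in every dimension.

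\begin{lem}\label{lem:bogomolov}
Let $G$ be a semistable torsion-free sheaf of rank $r$ and slope $\mu$ on $\PP^m$, $m\geq2$. Then
$$
\delta(G)\geq\frac r2\,\{\mu\}(1-\{\mu\})\ .
$$
In particular, if $|\mu|\leq\frac12$ then $e(G)\leq\frac14|\deg G|\leq\delta(G)$.
\end{lem}

\begin{proof}
The sheaf $\cE_G$ on $\CC^{m+1}$ is locally free at points arbitrarily close to the origin. By Theorem \ref{thm:family} (II), together with \eqref{eqn:additive} and \eqref{eqn:vertex},
$$
-\frac r2\,\beta(a)\leq\delta(G)-\frac r2\,\beta(\mu-a)
$$
for all $a$. The first statement is the case $a=\mu$. If $|\mu|\leq\frac12$, then $\{\mu\}(1-\{\mu\})=|\mu|(1-|\mu|)\geq\frac12|\mu|$ and $e(G)=\frac12r\mu^2\leq\frac14r|\mu|$.
\end{proof}

In particular, $\nu(G)\geq0$ for every torsion-free sheaf $G$ on $\PP^m$.

\subsection{A bound for the rank}

We need three known facts about torsion-free sheaves on $\PP^m$.

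\begin{itemize}
\item[(a)] If $G$ has a filtration with torsion-free factors $G_j$, then $e(G)\leq\sum_je(G_j)$. Indeed, the HN polygon of $G$ lies below that of $\bigoplus_jG_j$, and $e$ is monotone with respect to the polygon \cite{Shatz}, \cite[Sec.\ 12]{AtiyahBott}.
\item[(b)] Let $G$ be semistable, $m\geq2$, and let $H$ be a general hyperplane. If $r_i$ and $\mu_i$ are the ranks and slopes of the HN factors of $G|_H$, then
$$
\sum_{i<j}r_ir_j(\mu_i-\mu_j)^2\leq2\rk(G)\,\delta(G)\ .
$$
This is \cite[Thm.\ 3.1]{Langer}. Equivalently, $e(G|_H)\leq e(G)+\delta(G)$.
\item[(c)] For fixed $m\geq2$, the reflexive sheaves for which $\rk$, $|\deg|$, $|\ch_2|$ and $\mu_{\max}$ are bounded above form a bounded family \cite{MaruyamaBound}, \cite[Thm.\ 4.4]{Langer}.
\end{itemize}

\begin{prop}\label{prop:rank}
For $m\geq1$ and $C>0$ there is a number $R_m(C)$ with the following property. Let $G$ be a reflexive sheaf on $\PP^m$ with $e(G)\leq C$, and with $\nu(G)\leq C$ if $m\geq2$. Then $G\simeq\cO^{\oplus s}\oplus G'$ for some $s$, where $\rk G'\leq R_m(C)$.
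\end{prop}

\begin{proof}
If $m=1$, then $G=\bigoplus\cO(a_i)$ with $\sum a_i^2\leq2C$, and we may take $R_1(C)=2C$. Let $m\geq2$, and let $H$ be a general hyperplane. Then $G|_H$ is reflexive with dual $G^*|_H$, and the HN filtration of $G$ restricts to a filtration with torsion-free factors. By (a) and (b),
$$
e(G|_H)\leq e(G)+\nu(G)\leq2C\ .
$$
If $m\geq3$, then also $\nu(G|_H)=e(G|_H)-\ch_2(G)\leq2\nu(G)\leq2C$. By induction,
$$
G|_H\simeq\cO^{\oplus s}\oplus K\ ,\qquad\rk K\leq R_{m-1}(2C)\ .
$$
We claim that $h^1(G(-1))$ and $h^1(G^*(-1))$ are at most a number $b$ which depends only on $m$ and $C$.

\medskip
\noindent{\bf The case $m=2$.} Here $G$ is locally free, and $G|_H=\bigoplus\cO(a_i)$ with $\sum a_i^2\leq4C$. The restriction sequences give
$$
h^0(G(-1))\leq\sum_{k\geq1}h^0(G|_H(-k))\leq4C\ .
$$
In the same way $h^2(G(-1))=h^0(G^*(-2))\leq4C$. By Riemann-Roch, $\chi(G(-1))=\ch_2(G)+\frac12\deg G$. We have $|\deg G|\leq4C$ and $|\ch_2(G)|=|e(G)-\nu(G)|\leq C$. Hence $h^1(G(-1))\leq11C$, and the same argument applies to $G^*$.

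\medskip
\noindent{\bf The case $m\geq3$.} The numbers $e(K)=e(G|_H)$ and $\nu(K)=\nu(G|_H)$ lie in $[0,2C]$, and $K$ has bounded rank. By (c), $K$ and $K^*$ belong to a bounded family. So there is a presentation $\cL_1\to\cL_0\to K^*\to0$, where $\cL_0$ and $\cL_1$ are taken from a finite list of direct sums of line bundles. Dualizing, $K$ is a subsheaf of $\cL_0^*$ whose quotient embeds in $\cL_1^*$. Since $\dim H\geq2$, line bundles on $H$ have no first cohomology, and we obtain
$$
h^1(G|_H(-k))=h^1(K(-k))\leq h^0(\cL_1^*(-k))\ .
$$
The same reasoning on $\PP^m$ shows that $H^1(G(-k))=0$ for large $k$. The restriction sequences then give
$$
h^1(G(-1))\leq\sum_{k\geq1}h^1(G|_H(-k))\leq\sum_{k\geq1}h^0(\cL_1^*(-k))\ ,
$$
which is bounded. Exchanging $K$ and $K^*$ gives the bound for $G^*$. This proves the claim.

\medskip
The pairing $H^0(G|_H)\times H^0(G^*|_H)\to\CC$ has rank at least $s$. By the claim, the images of $H^0(G)$ and $H^0(G^*)$ have codimension at most $b$ in these two spaces. So the pairing $H^0(G)\times H^0(G^*)\to\CC$ has rank $s'\geq s-2b$. This gives maps $\cO^{\oplus s'}\to G\to\cO^{\oplus s'}$ whose composition is the identity. We may therefore take $R_m(C)=R_{m-1}(2C)+2b$.
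\end{proof}

\subsection{Proof of Theorem \ref{thm:acc}}

Let $x$ be a point of density $\Theta\leq C$ for an ideal HYM connection $(A,\Sigma)$. Choose a $(-\frac12)$-optimal extension of the sheaf which carries $A$. Let $G_i$ be the HN factors of its restriction $G$ to $D$, with ranks $r_i$ and degrees $d_i$. By Lemmas \ref{lem:cone} and \ref{lem:existence},
$$
\Theta=\sum_i\delta(G_i)+\mult_x\Sigma\ .
$$
Lemma \ref{lem:bogomolov} gives $|d_i|\leq4\delta(G_i)$, and it shows that $\delta(G_i)-e(G_i)=-\ch_2(G_i)$ is nonnegative. This last number lies in $\frac12\ZZ$. Therefore
\begin{equation}\label{eqn:shape}
\Theta=\frac k2+\sum_{d_i\neq0}\frac{d_i^2}{2r_i}\ ,\qquad k\in\ZZ\ ,\quad0\leq k\leq2C\ ,\quad\sum_i|d_i|\leq4C\ .
\end{equation}
For a given $C$ there are finitely many choices for $k$ and for the list of nonzero $d_i$, whatever the rank and the dimension.

(I) By \eqref{eqn:shape}, $\Theta$ is rational. Given a bounded sequence in $\cD$, pass to a subsequence along which $k$ and the list of nonzero $d_i$ are constant. Pass to a further subsequence along which each of the corresponding $r_i$ is nondecreasing. Then the densities are nonincreasing. So there is no bounded strictly increasing sequence in $\cD$.

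(II) Each $G_i^{**}$ is semistable and reflexive on $\PP^{n-1}$. It satisfies $e(G_i^{**})=e(G_i)\leq C$ and $\nu(G_i^{**})\leq\delta(G_i)\leq C$. By Proposition \ref{prop:rank}, it is the direct sum of a trivial bundle and a sheaf of rank at most $R_{n-1}(C)$. If $d_i\neq0$, semistability excludes a trivial summand, so $r_i\leq R_{n-1}(C)$. Hence \eqref{eqn:shape} leaves only finitely many values for $\Theta$.

There are at most $4C$ factors with $d_i\neq0$, and at most one with $d_i=0$. Also $\Gr(G)^{**}=\bigoplus_i\Gr(G_i^{**})^{**}$, by the uniqueness of the double dual of the graded sheaf \cite[Sec.\ 1.6]{HuybrechtsLehn}. So $\Gr(G)^{**}$ is the direct sum of a trivial bundle and a sheaf of rank at most $R(n,C)=(4C+1)R_{n-1}(C)$. The statement about the tangent connection follows from Theorem \ref{thm:chen-sun}.

(III) The bundle $G=T_{\PP^{n-1}}(-1)$ is stable. By the Euler sequence it has rank $n-1$, degree $1$ and $\ch_2=-\frac12$. By Lemma \ref{lem:cone}, the cone over $G$ has density
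$$
\delta(G)=\frac12+\frac1{2(n-1)}
$$
at its vertex. \qed

\end{document}
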